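\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\KK{{\mathbb K}}
\newcommand\D{{\mathcal D}}
\newcommand\F{{\mathcal F}}
\newcommand\R{{\mathcal R}}
\newcommand\A{{\mathcal A}}
\newcommand\n{{\mathsf n}}
\newcommand\ad{\operatorname{ad}}
\newcommand\step[1]{\medskip\noindent\textit{#1}}

\title{The classification of bispectral polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the sequences of polynomials which are eigenfunctions of a differential operator and satisfy a recurrence relation of finite length for multiplication by some polynomial $Q$. The order of the operator, the length of the recurrence and the degree of $Q$ are arbitrary, and finitely many degrees may be missing. These sequences are exactly the Darboux transforms of four explicit families. Besides the Jacobi and Bessel polynomials and the polynomials of Horozov type, the list contains a two-parameter family of eigenfunctions of a fourth-order operator and a family of deformations of Konhauser's biorthogonal polynomials. The classification was previously known for $Q=x$ and for operators of order two.
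\end{abstract}

\maketitle

\section{Introduction and main results}

The polynomials of Hermite, Laguerre, Jacobi and Bessel solve two eigenvalue problems at once: a second-order differential equation in the variable and a three-term recurrence relation in the degree. In 1929 S. Bochner \cite{B} showed that the first property essentially characterizes them. H.L. Krall \cite{Kr} asked in 1938 which orthogonal polynomials are eigenfunctions of operators of higher order. Since the work of J.J. Duistermaat and F.A. Gr\"unbaum \cite{DG}, such questions have been regarded as instances of the bispectral problem.

A sequence of complex polynomials $(q_n)_{n\ge n_0}$, $\deg q_n=n$, is called \emph{bispectral} if, for all large $n$,
\begin{align}
Lq_n&=\lambda_nq_n,\label{eig}\\
Q(x)q_n&=\sum_{j=-s}^{s}a_{n,j}q_{n+j}.\label{rec}
\end{align}
Here $L$ is a differential operator of positive order with rational coefficients, $Q$ is a nonconstant polynomial, and $L,Q,s$ do not depend on $n$. We call $Q$ a \emph{multiplier} of the sequence.

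The case $Q=x$ is now understood. Many solutions of Krall's problem were constructed by adding masses to classical weights or by applying Darboux transformations (see \cite{GH,GY,Il,KK}). K. Castillo and B. Shapiro \cite{CS} have recently solved that problem. Castillo \cite{C} then treated recurrences of any length with $Q=x$, answering a question of E. Horozov, B. Shapiro and M. Tater \cite{HST}: the additional solutions are Darboux transforms of the polynomials constructed by Horozov in \cite{Ho}.

Many known bispectral sequences, however, do not admit the multiplier $x$. A.J. Dur\'an and M.D. de la Iglesia \cite{DI1,DI2}, extending work of H. Bavinck \cite{Ba} and others, found differential equations for discrete Laguerre-Sobolev and Jacobi-Sobolev polynomials with integer parameters. The natural multiplier in the Jacobi case is $(x+1)^{m_1}(x-1)^{m_2}$. Multipliers of higher degree are also needed for the Laguerre and Jacobi type polynomials of \cite{DI3,DI4}, the Krall-Hermite and Krall-Bessel polynomials \cite{GHH}, the exceptional polynomials \cite{Du} and the exceptional Krall polynomials \cite{KM}. All of these are built from classical polynomials. When $L$ has order two, M.\'A. Garc\'ia-Ferrero, D. G\'omez-Ullate and R. Milson \cite{GGM} proved that \eqref{eig} alone forces $L$ to be a Darboux transform of an operator in Bochner's list.

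In this paper we solve \eqref{eig}--\eqref{rec} with no restriction on $L$, $Q$ or $s$. To describe the answer we write
\[
\partial=\frac{d}{dx},\qquad \theta=x\partial,\qquad T=\partial+1,\qquad \vartheta=xT=\theta+x,\qquad E_r=T^r-1 .
\]

\begin{definition}\label{basic}
The \emph{basic operators} $H$, and the rings of differential operators $\D_H$ attached to them, are the following. In all cases $a,b\in\CC$, and $\phi$ is any polynomial with $\phi(0)=0$.
\begin{enumerate}
\item[(I)] $H=\ell(x)\partial^2+(ax+b)\partial$, with $\ell$ a monic quadratic polynomial; $\D_H=\CC(x)[\partial]$.
\item[(II)] $H=x^2E_2^2+(a\vartheta+b)E_2$; $\D_H=\CC(x^2)[\vartheta]$.
\item[(III)] $H=\theta+rG\phi'(G)$, where $r\ge1$ and $G=\partial^r\gamma(\theta)$ for a nonzero polynomial $\gamma$; $\D_H=\CC(x^r)[\theta]$.
\item[(IV)] $H=(\vartheta+a)E_r+rG\phi'(G)$, where $r\ge2$ and
\[
G=E_rG_rG_{r-1}\cdots G_1,\qquad G_j=xE_r+(a-j)T^{r-1};
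\]
$\D_H=\CC(x^r)[\vartheta]$.
\end{enumerate}
\end{definition}

For large $n$, a basic operator has a unique monic polynomial eigenfunction $p_n$ of degree $n$. The eigenvalues are $n(n+a-1)$, $2n(2n+a-2)$, $n$ and $rn$, respectively. Type I gives the Jacobi and Bessel polynomials. Type III gives $p_n=e^{\phi(G)}x^n$. For $r=1$ these are Horozov's polynomials, which include the monomials and the Hermite and Laguerre polynomials. Type IV gives
\[
p_n=e^{\phi(G)}\big((\vartheta+a)T^r\big)^n1 .
\]
For $\phi=0$ these are multiples of the biorthogonal polynomials $Y_n^{a-1}(-x;r)$ of J.D.E. Konhauser \cite{Ko}. Fourth-order operators of the same shape as type II, together with five-term recurrences, occur in the work of J. Hilgert, T. Kobayashi, G. Mano and J. M\"ollers \cite{HKMM}. To our knowledge the full two-parameter family II, and the family IV with $\phi\neq0$, are new.

\begin{theorem}\label{main}
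Let $L$ be a differential operator of positive order with rational coefficients which has a polynomial eigenfunction $q_n$ of every large degree $n$. The following conditions are equivalent.
\begin{enumerate}
\item The sequence $(q_n)_n$ satisfies a recurrence relation \eqref{rec}.
\item After an affine change of variable, there are a basic operator $H$, a nonconstant polynomial $h$, a nonzero $P\in\D_H$ and a nonzero rational function $w$ such that
\[
L\,wP=wP\,h(H).
\]
\end{enumerate}
In that case there is an integer $\kappa$ such that $q_n$ is proportional to $wPp_{n-\kappa}$ for all large $n$.
\end{theorem}

The operators $P$ which occur are exactly those appearing in a factorization $f(H)=\tilde PP$ in $\D_H$, with $f$ a nonzero polynomial (see \eqref{fact}; conversely, such a factorization gives $L=wPH\tilde Pw^{-1}$, where $w$ clears denominators). These are the bispectral Darboux transformations of \cite{BHY,KR}. The theorem says that this construction, applied to the four basic families, produces every bispectral sequence. The families II and IV, which do not appear in \cite{C,CS,GGM}, cannot be left out (see Section \ref{ex}). For $Q=x$, the papers \cite{C,CS} also determine which transformations keep $x$ as a multiplier; we do not address that finer question.

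The first part of the next corollary shows that the starting point of \cite{DI1,DI2,DI3,DI4}, a combination of a fixed number of consecutive known polynomials, involves no loss of generality.

\begin{corollary}\label{cor1}
Let $(q_n)_n$ be a monic bispectral sequence. After an affine change of variable the following hold.
\begin{enumerate}
\item For large $n$ we have $q_n=w_1(x)\sum_j\beta_j(n)p_{n+j}$, where $(p_n)_n$ is a basic family, the sum is finite, and $w_1$ and the $\beta_j$ are rational functions.
\item The multipliers and the constants form a subalgebra of finite codimension in $\CC[x^r]$ for some $r\ge1$.
\item The eigenvalues of the differential operators having $q_n$ as an eigenfunction for all large $n$ form a subalgebra of finite codimension in $\CC[n]$, or in $\CC[(n-c)^2]$ for some $c\in\CC$.
\end{enumerate}
\end{corollary}

A sequence $(q_n)_{n\ge0}$ is (left) orthogonal for a bilinear form if $\langle q_n,q\rangle=0$ when $\deg q<n$, and $\langle q_n,q_n\rangle\ne0$. The following consequence requires no integral representation, symmetry or positivity of the form.

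\begin{corollary}\label{cor2}
Let $(q_n)_{n\ge0}$ satisfy \eqref{eig} and be orthogonal for a bilinear form such that $\langle Qp,q\rangle=\langle p,Qq\rangle$ for some nonconstant polynomial $Q$ and all $p,q$. Then condition (2) of Theorem \ref{main} holds with $H$ either of order at most two or of type II.
\end{corollary}

In Section \ref{s2} we reduce the problem to operators whose eigenvalues are linear or quadratic in $n$. In Section \ref{s3} we prove that (2) implies (1). In the linear case (Section \ref{s4}), the operators acting on the sequence by banded matrices turn out to form a generalized Weyl algebra, to which an argument of J. Dixmier \cite{Di} applies. In the quadratic case (Section \ref{s5}) we show that the order is two or four, and we identify the operator by N. Katz's rigidity argument \cite{Ka2}. Two auxiliary lemmas are proved in the Appendix. The classifications in \cite{C,CS,GGM} are not used.

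\section{Preliminaries}\label{s2}

Let $\Psi$ be the skew field of formal series $D=\sum_{j\le m}x^ja_j(\theta)$, where the $a_j$ are rational functions and $a(\theta)x=xa(\theta+1)$. If $a_m\ne0$, we call $m$ the \emph{degree} of $D$ and $x^ma_m(\theta)$ its \emph{leading term}. Expansion at infinity embeds $\CC(x)[\partial]$ in $\Psi$, and for differential operators the $a_j$ are polynomials. The coefficient of the highest derivative of a differential operator is called its \emph{principal coefficient}.

It is convenient to allow the $q_n$ to be rational functions of degree $n$ with a common denominator. We say that $L$ is \emph{bispectral} if it has such eigenfunctions for all large $n$ and they satisfy \eqref{rec}. This property is preserved by affine changes of variable and by \emph{gauge transformations} $L\mapsto w^{-1}Lw$, $0\neq w\in\CC(x)$.

A nonzero differential operator of degree $m$ sends $q_n$ to a function of degree $n+m$ for large $n$. Applying this to $L$ minus a constant, we see that \eqref{eig} forces the leading term of $L$ to be $\lambda(\theta)$, with $\lambda$ a nonconstant polynomial and $\lambda_n=\lambda(n)$. For a fixed $C$ and large $n$ we have $\lambda(m)\ne\lambda(n)$ for $-C\le m<n$. Hence $q_n$ is eventually unique up to a factor, and we take it monic.

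Since $\lambda(t)-\lambda(t-j)\not\equiv0$ for $j\ge1$, there is a unique $W=1+\sum_{j\ge1}x^{-j}c_j(\theta)$ with $LW=W\lambda(\theta)$. The same recursion shows that $c_j(n)$ is the coefficient of $x^{n-j}$ in $q_n$, for fixed $j$ and large $n$. We put
\[
\n=W\theta W^{-1},\qquad S=WxW^{-1},\qquad M_j=S^j\CC(\n),\qquad \R=\bigoplus_{j\in\ZZ}M_j .
\]
Thus $L=\lambda(\n)$ and $\R$ is an algebra. Each $D\in\Psi$ has a unique expansion $D=\sum_{j\le\deg D}S^jb_j(\n)$. The $j$ with $b_j\neq0$ are the \emph{shifts} of $D$. If $D$ is a differential operator, then for each fixed $J$ and all large $n$,
\begin{equation}\label{approx}
\deg\Big(Dq_n-\sum_{j\ge-J}b_j(n)q_{n+j}\Big)<n-J .
\end{equation}
We write $\F=\R\cap\CC(x)[\partial]$. By the next lemma, this is the Fourier algebra of the sequence in the sense of \cite{CY}.

\begin{lemma}\label{band}
A differential operator $D$ lies in $\F$ if and only if there is an $s$ such that $Dq_n$ is a combination of $q_{n-s},\dots,q_{n+s}$ for all large $n$. In that case $Dq_n=\sum_jb_j(n)q_{n+j}$ for large $n$.
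\end{lemma}

\begin{proof}
If such an $s$ exists, \eqref{approx} gives $b_j=0$ for $j<-s$. Conversely, let the shifts of $D$ lie in $[-s,s]$ and consider the polynomial
\[
\Phi(\alpha,\beta)=\sum\Phi_{ik}\alpha^i\beta^k=\prod_{|j|\le s}\ \prod_{t:\,\lambda(t)=\beta}\big(\alpha-\lambda(t+j)\big),
\]
where roots are counted with multiplicity. Since $\Phi(\lambda(t+j),\lambda(t))=0$ for $|j|\le s$, we have $\sum\Phi_{ik}L^iDL^k=0$. So $\Phi(L,\lambda(n))$ annihilates $e_n=Dq_n-\sum b_j(n)q_{n+j}$. If $e_n\ne0$ has degree $m$, then $\Phi(\lambda(m),\lambda(n))=0$, which implies $|m|=n+O(1)$. The $e_n$ have a common denominator, so $m=n+O(1)$. For large $n$ this contradicts \eqref{approx}.
\end{proof}

The next lemma extracts local information from the absence of arbitrarily high poles. For second-order operators, part (2) is the trivial monodromy property in \cite{GGM}.

\begin{lemma}\label{local}
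Let $\omega\ne0$ be a polynomial and let $U$ have finite codimension in $\omega^{-1}\CC[x]$. Let $D\in\CC(x)[\partial]$ have order $N\ge1$ and principal coefficient $\ell$, and assume $DU\subset U$. For $x_0\in\CC$ put $t=x-x_0$ and write
\[
D=t^{-j}\chi(t\partial)+t^{-j+1}\chi_1(t\partial)+\cdots,\qquad\chi\ne0 .
\]
\begin{enumerate}
\item If $j>0$, then $\chi$ has an integer root in each class modulo $j$. Hence $j\le\deg\chi\le N$, and $\ell$ is a polynomial.
\item If $\ell(x_0)\ne0$, then for every $\lambda\in\CC$ the equation $Du=\lambda u$ has at worst a regular singularity at $x_0$, and all its solutions are meromorphic there.
\item If $D=\theta+\eta(x)$, then a gauge transformation makes $\eta$ a polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
The orders of vanishing at $x_0$ of the elements of $U$ are bounded below and, by finite codimension, include all large integers. The least one in a class modulo $j$ must be a root of $\chi$. Moreover $\ell$ vanishes to order at least $N-j\geq0$. This proves (1).

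In (2) we get $j=\deg\chi=N$, so the singularity is regular. The closure $\bar U$ of $U$ in $\CC((t))$ is stable under $D$ and contains $t^b\CC[[t]]$ with finite codimension for large $b$. For large $b$, the operator $D-\lambda$ maps $t^{b+N}\CC[[t]]$ bijectively onto $t^b\CC[[t]]$. Its kernel in $\bar U$ is therefore isomorphic to the kernel of the induced map
\[
\bar U/t^{b+N}\CC[[t]]\longrightarrow\bar U/t^b\CC[[t]],
\]
which has dimension at least $N$. Formal solutions at a regular singularity converge.

In (3), $\eta$ has no pole at $0$ by (1), and the other poles of $\eta/x$ are simple with integer residues by (2). So $\eta+xw'/w$ is a polynomial for a suitable rational $w$.
\end{proof}

\begin{lemma}\label{ring}
Let $L$ be bispectral with multiplier $Q$. Then $\D(L)=\CC(Q)\F=\F\,\CC(Q)$ is an algebra, independent of $Q$. It has the form $\CC(y)[\nabla]$, where $y$ is a polynomial in $x$ and $\nabla$ is a first-order operator with $[\nabla,y]=1$.
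\end{lemma}

\begin{proof}
If $v\in\CC[Q]$ and $D\in\F$ has order $N$, then $(\ad v)^{N+1}D=0$. Thus $v^{N+1}D\in\F v$ and $Dv^{N+1}\in v\F$, so the two products coincide and form an algebra. The functions in it form a finite-dimensional domain over $\CC(Q)$, hence a field. This gives independence of $Q$. By L\"uroth's theorem the field is $\CC(y)$, and $y$ can be chosen polynomial because $Q$ is one.

Repeated commutators of $L$ with $y$ give a first-order operator, which we normalize to obtain $\nabla$. If $D=\sum_{i\le N}a_i(x)\nabla^i\in\D(L)$, then $(\ad y)^ND$ shows that $a_N\in\CC(y)$. By induction all $a_i\in\CC(y)$.
\end{proof}

Let $\D=\CC(y)[\nabla]$ be any ring of this form. It has left and right division with remainder. In particular, if a quotient of two elements of $\D$ is a differential operator, it belongs to $\D$. We say that $L,L'\in\D$ are \emph{equivalent over $\D$} if $L'P=PL$ for some nonzero $P\in\D$. Then $L$ preserves the finite-dimensional space of local solutions of $Pu=0$, so a nonzero polynomial $f(L)$ annihilates this space. Division gives $\tilde P\in\D$ with
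\begin{equation}\label{fact}
f(L)=\tilde PP,\qquad f(L')=P\tilde P,\qquad L\tilde P=\tilde PL' .
\end{equation}
Hence this is an equivalence relation.

We call a multiplier $Q$ \emph{balanced} if its lowest shift is $-\deg Q$. The following lemma is a version of the basic construction of \cite{BHY,KR}. Primes refer to objects attached to $L'$.

\begin{lemma}\label{darboux}
Let $L$ be bispectral and $0\neq P\in\D(L)$. Let $L'$ be $PLP^{-1}$ or $P^{-1}LP$, and assume that it is a differential operator. Then $L'$ is bispectral and $\D(L')=\D(L)$. The same conjugation maps $\n$ to $\n'$ plus a constant and $M_j$ onto $M_j'$. If $L$ has a balanced multiplier, so does $L'$.
\end{lemma}

\begin{proof}
By \eqref{fact} it suffices to treat $L'=PLP^{-1}$. Let $x^\kappa a(\theta)$ be the leading term of $P$. Then $L'$ has the eigenfunctions $Pq_{n-\kappa}$, and $W'=PW(x^\kappa a(\theta))^{-1}$. This gives the claims on $\n$ and $M_j$.

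Choose a nonconstant $v\in\CC[Q]$ with $vP,\tilde Pv\in\F$. For $D\in\F$,
\[
P^{-1}(vDv)P=f(L)^{-1}(\tilde Pv)D(vP)\in\R .
\]
Thus $v\F v\subset\F'$. So $v^2$ and $v^3$ are multipliers for $L'$, and $\D(L)\subset\D(L')$. The opposite inclusion follows by using $\tilde P$. Finally, lowest shifts add under multiplication in $\R$, and $(vP)(P^{-1}v^2P)=v^2(vP)$. Hence $v^2$ has the same lowest shift for $L$ and for $L'$, and it is balanced if $Q$ is.
\end{proof}

Let $\KK\subset\Psi$ be the skew field of fractions of $\D=\D(L)$.

\begin{lemma}\label{norm}
Let $B\subset\KK$ be a subalgebra which is finitely generated as a left module over $B\cap\D$. Then $P^{-1}BP\subset\D$ for some nonzero $P\in\D$.
\end{lemma}

\begin{proof}
The left $\D$-module $\D B$ is finitely generated. Its generators have a common right denominator and left ideals of $\D$ are principal, so it is cyclic. As it contains $1$, it equals $\D P^{-1}$ with $P\in\D$. It is stable under right multiplication by $B$.
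\end{proof}

The separation of shifts in the next proof was used for $Q=x$ by Castillo \cite[Section 2]{C}.

\begin{lemma}\label{dich}
Every bispectral operator $L$ is equivalent over $\D(L)$ to one which satisfies (A) or (B).
\begin{enumerate}
\item[(A)] $\n\in\F$.
\item[(B)] $\n\notin\KK$, and $L$ is a polynomial in $(\n-c)^2\in\F$ for some $c\in\CC$. The set of shifts of each element of $\F$ is symmetric about $0$ and is contained in the group $\deg\KK^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\n\in\KK$, Lemma \ref{norm} with $B=\CC[\n]$ and Lemma \ref{darboux} give (A). Assume $\n\notin\KK$. Let $e=\deg\lambda$, and choose $c$ so that $\lambda(c+t)$ has no term in $t^{e-1}$.

The ring $\Lambda=\CC(L)\otimes\CC(L)$ acts on $\R$ by left and right multiplication and preserves $\KK\cap\R$. On $M_j$ it acts by right multiplication through the homomorphism
\[
\pi_j:\ f_1(L)\otimes f_2(L)\longmapsto f_1(\lambda(\n+j))f_2(\lambda(\n)).
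\]
The image of $\pi_j$ is a field between $\CC(L)$ and $\CC(\n)$. For $j\ne0$ it is $\CC(\n)$: this is clear if $e=1$, and otherwise the image contains polynomials of the coprime degrees $e$ and $e-1$. Consequently $\KK\cap M_j=0$ for $j\neq0$, since otherwise $M_j\subset\KK$ and $\n\in\KK$.

The maximal ideal $\ker\pi_0$ differs from all the other $\ker\pi_j$. Suppose that $\ker\pi_i=\ker\pi_j$ with $i\neq j$. Then some M\"obius transformation $\iota$ satisfies $\lambda(\iota(t))=\lambda(t)$ and $\lambda(\iota(t)+i)=\lambda(t+j)$. The first identity gives $\iota(t)-c=\zeta(t-c)$ with $\zeta^e=1$, and the second gives $i=\zeta j$. So $i=-j$ and $\iota(t)=2c-t$.

Let $D\in\F$ have a shift $j\ne0$; the multiplier $Q$ is such an element. By the Chinese remainder theorem, the component $D_j$ of $D$ in $M_j\oplus M_{-j}$ belongs to $\KK$. Since $\KK\cap M_j=0$, the number $-j$ is also a shift and $\ker\pi_j=\ker\pi_{-j}$. Also $|j|=\deg D_j\in\deg\KK^*$. It follows that $\lambda$ is a polynomial in $(t-c)^2$, and that an element of $\Lambda$ sent to $(\n-c)^2$ by $\pi_j$ has the same image under $\pi_{-j}$. Thus $D_j(\n-c)^2\in\KK$, and so $(\n-c)^2\in\KK$.

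Now apply Lemmas \ref{norm} and \ref{darboux} with $B=\CC[(\n-c)^2]$. The new operator again has $\n\notin\KK$, so the statements about shifts hold for it.
\end{proof}

\section{Generalized Weyl algebras and the basic operators}\label{s3}

Let $g$ be a polynomial of degree $\mu\ge1$. The \emph{generalized Weyl algebra} $\A$ has generators $X,\Theta,G$ and relations
\[
[\Theta,X]=X,\qquad[\Theta,G]=-G,\qquad XG=g(\Theta),\qquad GX=g(\Theta+1).
\]
It is the subalgebra of $\CC[\Theta][X^{\pm1}]$ generated by $X$, $\Theta$ and $G=X^{-1}g(\Theta)$. The triple $(G,-\Theta,X)$ satisfies the same relations with $g(1-t)$ in place of $g(t)$. For a polynomial $\phi$, the derivation $\ad\phi(X)$ lowers the degree in $\Theta$, so it is locally nilpotent. By symmetry so is $\ad\phi(G)$. Their exponentials are automorphisms, and
\begin{equation}\label{auto}
e^{\ad\phi(G)}\Theta=\Theta+G\phi'(G),\qquad e^{\ad\phi(X)}\Theta=\Theta-X\phi'(X).
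\end{equation}

The elements $X^i\Theta^j$ ($i,j\ge0$) and $G^i\Theta^j$ ($i\ge1$, $j\ge0$) form a basis of $\A$. Let $k(D)$ and $k'(D)$ be the largest exponents of $X$ and of $G$ in the expansion of $D$, or zero if none occurs. The following lemma adapts Dixmier's argument for the Weyl algebra \cite{Di}; see \cite{BJ} for generalized Weyl algebras. We need this precise form, so a proof is included in the Appendix.

\begin{lemma}\label{dix}
Let $D\in\A\setminus\CC$ be such that $\ad D$ is locally nilpotent, and write $k=k(D)$, $k'=k'(D)$.
\begin{enumerate}
\item If $k'=0$ then $D\in\CC[X]$, and if $k=0$ then $D\in\CC[G]$.
\item If $0<k\le k'$, then $k'=(\mu l-1)k$ for some integer $l\ge1$, and for a suitable $c\in\CC$ the automorphism $e^{\ad cG^l}$ keeps $k$ and lowers $k'$.
\item If $0<k'\le k$, then $k=(\mu l-1)k'$ for some integer $l\ge1$, and for a suitable $c\in\CC$ the automorphism $e^{\ad cX^l}$ keeps $k'$ and lowers $k$.
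\end{enumerate}
\end{lemma}

We use two realizations of these algebras. For a nonconstant polynomial $\gamma$, the first is given by the triple $(x^r,\theta/r,G)$, where
\begin{equation}\label{real1}
G=x^{-r}\gamma(\theta),\qquad H_\gamma=\theta+rG\phi'(G).
\end{equation}
For $r\ge2$ and $\gamma$ monic of degree $r+1$, the second is given by $(Z,J/r,G)$, where
\begin{equation}\label{real2}
Z=x^{-r}\gamma(\vartheta),\quad J=Z-\vartheta,\quad G=\gamma(-J)Z^{-1},\quad H_\gamma=J+rG\phi'(G).
\end{equation}
Indeed $[J,Z]=rZ$. Moreover $x^r=\gamma(Z-J)Z^{-1}$ differs from $G$ by a noncommutative polynomial in $J$ and $Z$. Hence $G\in\CC(x^r)[\vartheta]$, and the second algebra contains both $x^r$ and $\vartheta$.

\begin{lemma}\label{roots}
Assume that $\gamma$ has an integer root in each class modulo $r$. Then the operator $H_\gamma$ in \eqref{real1} is equivalent over $\CC(x^r)[\theta]$ to a basic operator of type III. Up to an additive constant, the operator $H_\gamma$ in \eqref{real2} is equivalent over $\CC(x^r)[\vartheta]$ to one of type IV. Conversely, every basic operator of type III or IV is some $H_\gamma$ plus a constant.
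\end{lemma}

\begin{proof}
Let $\gamma(b)=0$ and $\tilde\gamma(t)=\gamma(t)(t-b-r)/(t-b)$. In the first realization $(\theta-b)G=\tilde G(\theta-b)$, so $H_\gamma$ and $H_{\tilde\gamma}$ are equivalent. In the second, conjugation by $\vartheta-b$ sends $Z,J$ to $\tilde Z,\tilde J$, and sends $G$ to
\[
\gamma(-\tilde J)\tilde Z^{-1}=(\tilde J+b)\,\tilde G\,(\tilde J+b)^{-1}.
\]
Therefore $R=(\vartheta-b)^{-1}(\tilde J+b)$ satisfies $H_\gamma R=RH_{\tilde\gamma}$. It belongs to $\CC(x^r)[\vartheta]$, because $R=Z(\vartheta-b)^{-1}-1$ and $\gamma(b)=0$.

We may thus move any root by a multiple of $r$, and assume that $0,1,\dots,r-1$ are roots. Then \eqref{real1} is exactly type III. In \eqref{real2} write $\gamma(t)=t(t-1)\cdots(t-r+1)(t-r+a)$ and $K=(\vartheta+a)E_r$. Then $Z=(\vartheta+a)T^r$ and $J=K+a$. From $[T,x]=1$ we get $T^jG_j=(K+a-j)T^{j-1}$, and hence
\[
Z\,E_rG_r\cdots G_1=K\prod_{j=1}^r(K+a-j)=(-1)^{r+1}\gamma(r-J)=(-1)^{r+1}Z\gamma(-J)Z^{-1}.
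\]
So the two definitions of $G$ agree up to a sign, which can be absorbed in $\phi$.
\end{proof}

\begin{lemma}\label{seeds}
Every basic operator $H$ is bispectral, and $\D_H\subset\D(H)$.
\end{lemma}

\begin{proof}
For type I this is the classical three-term recurrence relation. For types III and IV, \eqref{auto} shows that $H/r$ is, up to a constant, the image of $\Theta$ under an automorphism of $\A$. So $\A$ is spanned by eigenvectors of $\ad H$. Since $H$ is an affine function of $\n$, each of them lies in some $M_j$. Thus $\A\subset\F$, which gives both claims.

For type II we expand $E_2=T^2-1$ and obtain
\begin{equation}\label{II}
H=G-2\tau^2+\kappa_0+x^2,\qquad\tau=\vartheta+\tfrac{a-2}4,\qquad G=x^{-2}g(\vartheta),
\end{equation}
where $\kappa_0$ is a constant and
\begin{equation}\label{gII}
g(t)=t(t-1)\big[(t-2)(t-3)+a(t-2)+b\big].
\end{equation}
We have $[\tau,x^2]=2x^2$ and $[\tau,G]=-2G$. Since $g(\vartheta)-(\tau-1)^4$ is at most quadratic in $\tau$, the commutator $[G,x^2]=g(\vartheta+2)-g(\vartheta)$ equals $8\tau^3$ plus an affine function of $\tau$. With $\{\cdot,\cdot\}$ denoting the anticommutator, we find $[H,\tau]=2(G-x^2)$ and
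\[
[H,[H,\tau]]=8\{G+x^2,\tau\}-4[G,x^2]=8\{H,\tau\}+\kappa_1\tau+\kappa_2
\]
for certain constants $\kappa_1,\kappa_2$. A nonzero shift $j$ of $\tau$ therefore satisfies
\[
(\lambda(t+j)-\lambda(t))^2=8(\lambda(t+j)+\lambda(t))+\kappa_1,\qquad\lambda(t)=4t^2+(2a-4)t .
\]
The coefficient of $t^2$ gives $j=\pm1$. So $\tau\in\F$. Then $G+x^2$ and $G-x^2$ lie in $\F$, and so does $x^2$.
\end{proof}

\begin{proof}[Proof that (2) implies (1) in Theorem \ref{main}]
By Lemmas \ref{seeds} and \ref{darboux}, the operator $w^{-1}Lw=Ph(H)P^{-1}$ is bispectral. Hence so is $L$. The last assertion of the theorem follows from the uniqueness of $q_n$, with $\kappa=\deg(wP)$.
\end{proof}

For the converse we may assume (A) or (B), by Lemmas \ref{darboux} and \ref{dich}. Then $L$ is a polynomial in $\n$ or in $(\n-c)^2$, respectively. It suffices to prove the following.

\begin{theorem}\label{red}
Assume (A) or (B). After an affine change of variable and a gauge transformation, there is a basic operator $H_0$ such that $\D(L)\subset\D_{H_0}$, and such that $\n$, respectively $(\n-c)^2$, is equivalent over $\D_{H_0}$ to a polynomial in $H_0$.
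\end{theorem}

\section{Linear eigenvalues}\label{s4}

\begin{proof}[Proof of Theorem \ref{red} in case (A)]
By Lemma \ref{band}, $\n q_n=nq_n$ for large $n$, so Lemma \ref{local} applies to $\n$. If $\n$ has order one, a translation and Lemma \ref{local}(3) turn it into $\theta$ plus a constant. This is type III with $r=1$ and $\phi=0$. We assume from now on that $\n$ has order $N\ge2$, and divide the proof into four steps.

\step{First step. A raising operator.}
As $\ad\n$ acts on $M_j$ by the scalar $j$, the algebra $\F$ is the sum of the spaces $\F\cap M_j$. If $S^jb(\n)\in\F$, then $b$ is a polynomial, because the leading term is $x^jb(\theta)$. Write $\deg\KK^*=d\ZZ$, $d>0$, and $X=S^d$. The $j$ with $\F\cap M_j\ne0$ generate $d\ZZ$, so $X\in\KK$. The top component of $Q$ shows that $S^{\deg Q}\in\F$.

Lemma \ref{norm} therefore applies to the algebra $B$ generated by $\n$ and $X$. If $P$ has leading term $x^\kappa a(\theta)$, the differential operator $P^{-1}XP\in M_d'$ has leading term $x^da(\theta)/a(\theta+d)$. This quotient must be a polynomial, so it is $1$ and $P^{-1}XP=(S')^d$. By Lemma \ref{darboux} we may then assume, with $\Theta=\n/d$, that
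\[
\CC[\Theta][X]\subset\F\subset\CC[\Theta][X^{\pm1}],\qquad[\Theta,X]=X .
\]
The operator $X$ has positive order, since otherwise $[\Theta,X]$ would have order $N-1>0$.

The first inclusion is strict. Otherwise $Q\in\CC[\Theta][X]$, and $Q\notin\CC[X]$ since $Q$ has order zero. Order the monomials first by the exponent of $\Theta$ and then by that of $X$. Scale $Q$ so that its largest term is $X^b\Theta^a$, where $a\ge1$ and $b\ge0$. We have
\[
[X^b\Theta^a,X^{b'}\Theta^{a'}]=(ab'-a'b)X^{b+b'}\Theta^{a+a'-1}+\text{smaller terms}.
\]
So the largest term of $(\ad Q)^lX$ has the coefficient $a(a+b)\cdots(a+(l-1)b)\ne0$ for every $l$. This is impossible, because $\ad Q$ lowers the order.

\step{Second step. $\F$ is a generalized Weyl algebra.}
By the first step, for each $j\ge0$ there is a monic polynomial $g_j$ such that $\F\cap M_{-jd}=X^{-j}g_j(\Theta)\CC[\Theta]$. Multiplying by $X$ on either side, and multiplying two such spaces, we get
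\[
g_j(t)\mid g_{j+1}(t),\qquad g_j(t)\mid g_{j+1}(t+1),\qquad g_{i+j}(t)\mid g_i(t)g_j(t-i).
\]
For $a,b\in\CC$ write $b\le a$ if $a-b$ is a nonnegative integer, and let $m(a,b)$ be the multiplicity of $a$ as a root of $g_{a-b}$. The three relations become
\[
m(a,b)\le m(a,b-1),\quad m(a,b)\le m(a+1,b),\quad m(a,c)\le m(a,b)+m(b,c).
\]
The function $\epsilon(a)=m(a,a-1)$ has finite support, and $m(a,b)\le\sum_{b<c\le a}\epsilon(c)$. So $m(a)=\max_bm(a,b)$ is finite and $0\le m(a)-m(a-1)\le\epsilon(a)$. Define
\[
g(t)=\prod_a(t-a)^{m(a)-m(a-1)},\qquad G=X^{-1}g(\Theta),
\]
and let $\A$ be the algebra generated by $X,\Theta,G$. Then $G^j=X^{-j}g(\Theta)\cdots g(\Theta-j+1)$, and this product vanishes to order $m(a)-m(a-j)$ at $\Theta=a$. Since $m(a,b)$ and $m(b)$ are at most $m(a)$,
\[
0\le m(a,b)-\big(m(a)-m(b)\big)\le\min\{m(b),m(a,b)\}\le e(b),
\]
where $e(b)=\min\{\sum_{c\le b}\epsilon(c),\sum_{c>b}\epsilon(c)\}$ has finite support. The lower bound says that $\F\subset\A$. The upper bound says that $\pi(\Theta)\A\subset\F$, where $\pi(t)=\prod_b(t-b)^{e(b)}$.

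Thus $I=\{D\in\D(L):D\A\subset\D(L)\}$ is a nonzero left ideal of $\D(L)$. It is stable under $\ad Q$, because $Q\in\A$. So it contains a nonzero function, and therefore $1$. We conclude that $\A\subset\D(L)\cap\R=\F$, that is, $\F=\A$. Finally $\mu=\deg g\ge1$, since $XG=g(\Theta)$ has positive order.

\step{Third step. Realizations of $\F$.}
Let $U$ be the span of all rational eigenfunctions of $\n$. It is stable under $\F$. The principal coefficient of $\n$ is a polynomial of degree less than $N$, because the leading term of $\n$ is $\theta$. So for $\n$ we have $j>0$ at every point in Lemma \ref{local}, and the order of vanishing of any eigenfunction is a root of $\chi$. Hence the elements of $U$ have a common denominator, and Lemma \ref{local} applies to every element of $\F$ of positive order.

Call $(Y,\Xi,V)$ a \emph{frame} if it is the image of $(X,\Theta,G)$ or of $(G,-\Theta,X)$ under an automorphism of $\A$, and $Q\in\CC[Y]$. Frames exist, by repeated application of Lemma \ref{dix} to $Q$.

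In a frame, $Y$ has order zero and is a polynomial in $x$. The relation $[\Xi,Y]=Y$ shows that $\Xi$ has order one and principal coefficient $Y/Y'$. Then $V$ has principal coefficient proportional to $Y^{\mu-1}/(Y')^\mu$. Both are polynomials by Lemma \ref{local}(1). The first condition makes $Y$ a multiple of $(x-x_0)^r$, and the second gives $r(\mu-1)\ge\mu(r-1)$. After a translation and a gauge transformation (Lemma \ref{local}(3)), we obtain
\begin{equation}\label{frame}
Y\in\CC x^r,\qquad r\le\mu,\qquad r\Xi=\theta+\eta(x),\qquad\D(L)=\CC(x^r)[\theta+\eta],
\end{equation}
with $\eta$ a polynomial. The last equality shows that $r$ does not depend on the frame.

\step{Fourth step. Conclusion.}
Fix a frame. Then $\ad Y$ is locally nilpotent and $k(Y)=r/d$. Choose $\sigma=e^{\ad\phi(G)}$ so that $k'=k'(\sigma^{-1}Y)$ is as small as possible. These automorphisms preserve leading terms, so $k=k(\sigma^{-1}Y)=r/d$. Put $X_0=\sigma X$ and $\Theta_0=\sigma\Theta$. They have degrees $d$ and $0$, and $\Theta=\Theta_0-G\phi'(G)$.

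Suppose that $k'=0$. Then $Y\in\CC[X_0]$, so $(X_0,\Theta_0,G)$ is a frame. Apply \eqref{frame} to it. We get $r=d$, and $\eta$ is constant because $\Theta_0$ has degree zero. Hence $G=x^{-r}\gamma(\theta)$ for a polynomial $\gamma$, which has an integer root in each class modulo $r$ by Lemma \ref{local}(1). Up to a constant, $r\Theta$ is the operator \eqref{real1} with $-\phi$ in place of $\phi$. Lemma \ref{roots} gives type III.

Suppose that $k'>0$. By minimality and Lemma \ref{dix}, we have $k>k'$ and $k=ek'$ with $e=\mu l-1\ge2$. The inequality $ek'd=r\le\mu$ then forces
\[
l=k'=d=1,\qquad r=\mu-1\ge2 .
\]
By Lemma \ref{dix}(3), for some $c\ne0$ the element $Y_1=e^{\ad cX}\sigma^{-1}Y$ has $k'(Y_1)=1$ and $k(Y_1)<\mu-1$. The same lemma now forces $k(Y_1)=0$, so $Y_1\in\CC[G]$. Applying $\sigma e^{-\ad cX}$ to $(G,-\Theta,X)$, we obtain a frame with
\[
\Xi=-\Theta_0-cX_0,\qquad V=X_0 .
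\]
Apply \eqref{frame} to this frame. Since $\Xi$ has degree one, so does $\eta$, and after a dilation $r\Xi=\vartheta+\beta$ with $\beta\in\CC$. Put $Z=-rcX_0$. The relations of the frame give $Z=x^{-r}\gamma(\vartheta)$, where $\gamma(t)$ is proportional to $g(1-(t+\beta)/r)$ and has degree $r+1$. The operator $J=Z-\vartheta=r\Theta_0+\beta$ has degree zero, so $\gamma$ is monic. Also $G=g(\Theta_0+1)X_0^{-1}$ is proportional to $\gamma(-J)Z^{-1}$. Hence $r\Theta$ has the form \eqref{real2}, up to a constant. Lemma \ref{local}(1), applied to $Z$ at $0$, shows that $\gamma$ has an integer root in each class modulo $r$. Lemma \ref{roots} gives type IV.
\end{proof}

\section{Quadratic eigenvalues}\label{s5}

In this case we identify the operator from its local data. Let $L_0,L_1\in\CC(y)[d/dy]$ have the same order $N$. For $\lambda\in\CC$, let $\mathcal N_\lambda$ be the connection of rank $N^2$ formed by the homomorphisms between the connections defined by $L_0-\lambda$ and $L_1-\lambda$. For $p\in\mathbb P^1$ put
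\[
\delta_p=N^2+\operatorname{Irr}_p(\mathcal N_\lambda)-h_p .
\]
Here $\operatorname{Irr}_p$ is the irregularity (the sum of the slopes), and $h_p$ is the dimension of the space of horizontal sections over the field of formal Laurent series at $p$. The next lemma is proved in the Appendix.

\begin{lemma}\label{rigid}
If $\sum_p\delta_p<2N^2$ for uncountably many $\lambda$, then $L_0$ and $L_1$ are equivalent over $\CC(y)[d/dy]$.
\end{lemma}

We have $\delta_p=0$ if all solutions of both equations are meromorphic at $p$. If both have a regular singularity at $p$, with the same exponents modulo $\ZZ$, then $\delta_p\le N^2-N$. Indeed, by the Jordan form, two $N\times N$ matrices with the same characteristic polynomial have at least $N$ independent intertwiners.

\begin{proof}[Proof of Theorem \ref{red} in case (B)]
Write $H=(\n-c)^2$. Let $N\ge2$ be its order and $\ell$ its principal coefficient. Lemma \ref{local} applies to $H$, with $U$ spanned by the $q_n$ of large degree. In particular $\ell$ is a polynomial. Below, $\lambda$ denotes a complex number outside a suitable countable set.

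\step{First step. The case $N=2$.}
This case is covered by \cite{GGM}, but Lemma \ref{rigid} with $y=x$ gives a short proof. Here $\ell$ is monic and quadratic. Let $H_0=\ell\partial^2+(ax+b)\partial$. Choose $a$, and add a constant to $H$, so that $H$ and $H_0$ have the same leading term. Then $\delta_\infty\le2$, and $\delta_p=0$ whenever $\ell(p)\ne0$. At a zero of $\ell$, Lemma \ref{local}(1) gives $j\le1$.

If $\ell$ has two simple zeros, then $j=1$ at both. They are regular singularities whose exponents do not depend on $\lambda$, and at each of them one exponent is an integer. Choose $b$ so that the other exponents of $H$ and $H_0$ agree at the first zero. By the Fuchs relation they agree modulo $\ZZ$ at the second. So $\sum\delta_p\le6$.

Otherwise we may take $\ell=x^2$. If $j=0$ at the origin, the singularity is regular. Take $b=0$. For both operators the monodromy at $0$ is inverse to that at $\infty$, so $\delta_0\le2$. If $j=1$, then $\chi(t)=b(t-\rho)$ with $\rho\in\ZZ$, and this defines $b\ne0$. At $0$ both equations have one formal Laurent solution and one solution $e^{b/x}x^\gamma(1+O(x))$. The Wronskian is $e^{b/x}x^\gamma$ times a rational function, so $\gamma$ is determined modulo $\ZZ$ by the exponents at infinity. Hence $\delta_0\le4+2-2$.

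In all cases $\sum\delta_p\le6<8$, and we obtain type I. From now on $N\ge3$.

\step{Second step. The principal coefficient.}
We use an ad-condition, in the spirit of \cite{DG}. Let $\Delta=\ad H$ and let $R$ be right multiplication by $H$. On $M_j$ we have $(\Delta-j^2)^2=4j^2R$. So each $v\in\F$ is annihilated by a product of operators $(\Delta-j^2)^2-4j^2R$. Dividing $\Delta^l$ by this product, we express $\Delta^lv$ through the terms $\Delta^iR^{i'}v$ with $i$ bounded and $2i'\le l$. Thus $\Delta^lv$ has order at most $lN/2+O(1)$.

Take a local coordinate $\xi$ with $H=\partial_\xi^N+\cdots$. If $v$ is a function, then
\[
\Delta^lv=N^l\,\frac{d^lv}{d\xi^l}\,\partial_\xi^{\,l(N-1)}+\text{terms of lower order}.
\]
Since $N-1>N/2$, every function in $\F$ is a polynomial in $\xi$. Write $\D(L)=\CC(y)[\nabla]$. Then $y$ is rational in $\xi$, and it is a polynomial in $\xi$ because $Q\in\CC[y]$ is one. Let $m$ be its degree in $\xi$.

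The coefficient $(dy/d\xi)^N$ of $\nabla^N$ in $H$ lies in $\CC(y)$. So it is a polynomial in $y$, of degree $N(m-1)/m$, and $m$ divides $N$. Moreover every preimage of a critical value of $y(\xi)$ is a critical point. A critical value therefore accounts for at least $m/2$ of the $m-1$ zeros of $dy/d\xi$. So there is at most one, and it has a single preimage. Adding constants to $y$ and $\xi$, we may assume that $y$ is proportional to $\xi^m$.

Now $\ell=(dx/d\xi)^N$ is proportional to $y^{N-N/m}(dy/dx)^{-N}$. As $\ell$ is a polynomial, $dy/dx$ vanishes only at zeros of $y$. After translating $x$ and scaling $y$, we obtain
\begin{equation}\label{princ}
y=x^r,\qquad\ell=Cx^{N-rN/m},\qquad r\le m,\qquad m\mid N .
\end{equation}

\step{Third step. The order is four.}
Write $\D(L)=\CC(x^r)[\theta+\eta]$ with $\eta\in\CC(x)$, and let $\theta\Omega=\eta\Omega$, $\Omega\neq0$. Then $H^\flat=\Omega H\Omega^{-1}$ belongs to $\CC(y)[d/dy]$. At infinity we may take $\Omega=e^Fx^\beta\Omega_1$, where $F$ is a polynomial without constant term and $\Omega_1=1+O(1/x)$. Let $d$ be the largest divisor of $r$ such that $F\in\CC[x^d]$, and put $z=x^d$, $k=r/d$. Regard $F$ as a polynomial in $z$. The $k$ polynomials $F(\zeta z)$, $\zeta^k=1$, are distinct. Conjugation by $\Omega_1$ maps $\KK$ into the series in $x^{-d}$, so $\deg\KK^*\subset d\ZZ$. By (B), all shifts of elements of $\F$ are multiples of $d$.

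We claim that $N\le2k$. Let $n$ be an indeterminate, and let $\Psi$ act $\CC(n)$-linearly on $x^n\CC(n)((1/x))$. For $\psi=Wx^n$ we have $\n\psi=n\psi$, and the map $D\mapsto D\psi$ is injective. The space $V=\sum_{i\in\ZZ}\CC(n)S^{id}\psi$ contains $\F\psi$. The extreme shifts of $Q$ are $\pm\deg Q$, so $V$ is generated over $\CC(n)[Q]$ by $2\deg Q/d$ elements. Hence $\D(L)\psi$ lies in a $\CC(n,Q)$-vector space of at most that dimension.

On the other hand, $\psi,\nabla\psi,\dots,\nabla^{N-1}\psi$ are independent over $\CC(n,y)$. Indeed, clear denominators in a relation and separate the even and odd powers of $n-c$. This gives
\[
D_0+D_1(\n-c)=0,\qquad D_\epsilon=\sum_{i<N}\sum_l c_{il\epsilon}(y)\nabla^iH^l .
\]
Since $\n\notin\KK$, both $D_\epsilon$ vanish, and comparing orders shows that all $c_{il\epsilon}$ vanish. As $[\CC(n,y):\CC(n,Q)]=\deg Q/r$, we get $N\deg Q/r\le2\deg Q/d$. This is the claim.

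For $2\nu\notin\ZZ$, the operator $H-\nu^2$ has formal solutions $x^{c\pm\nu}(1+O(1/x))$. The operator $H^\flat$ is invariant under multiplication of $x$ by $r$th roots of unity. So $H^\flat-\nu^2$ has the $2k$ independent formal solutions
\begin{equation}\label{formal}
e^{F(\zeta z)}x^{\beta+c\pm\nu}(1+O(1/x)),\qquad\zeta^k=1 .
\end{equation}
Therefore $N=2k$ and $k\ge2$. Removing one first-order right factor for each solution in turn, we get
\begin{equation}\label{split}
H-\nu^2=Cx^{-rN/m}\prod_{i=1}^N\Big(\theta-x\frac{dF_i}{dx}-\alpha_i\Big),\qquad\alpha_i\in\CC[[1/x]],
\end{equation}
where $F_i$ runs twice through the differences $F(\zeta z)-F(z)$. For $\zeta\ne1$ let $e_\zeta\ge1$ be the degree in $z$ of this difference. Since $H-\nu^2$ has degree zero,
\[
\sum_{\zeta^k=1,\ \zeta\ne1}e_\zeta=\frac{k^2}{m}.
\]
By \eqref{princ}, $m\ge k$ and $m\mid2k$. If $m=k$, exactly one $e_\zeta$ equals $2$. As $e_\zeta=e_{1/\zeta}$, this is $e_{-1}$, which is impossible because $e_{-1}$ is odd. So $m=2k$ and $k-1\le k/2$. We conclude that
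\[
k=2,\qquad N=m=4,\qquad e_{-1}=1,\qquad y=z^2,\qquad d\in\{1,2\}.
\]

\step{Fourth step. The local data.}
Put $\theta_z=z\,d/dz=\theta/d$, and rescale $\eta$ so that the generator of $\D(L)$ is $\Xi=\theta_z+\eta$. We may add any element of $\CC(y)$ to $\eta$; this changes $F$ by a polynomial in $y$. We first choose $\eta$ so that, for a constant $C_1$,
\[
C_1z^2H=\Xi^4+b_2\Xi^2+b_1\Xi+b_0=\theta_z^4+a_3\theta_z^3+\dots+a_0,\qquad b_i\in\CC(y).
\]
Then $a_3=4\eta$. Comparing with \eqref{split}, we find $F(z)+F(-z)=0$. Since $e_{-1}=1$, a dilation makes $F=z$.

We show that the $a_i$ are regular at $0$. If not, then $j>2d$ and $\deg\chi\le3$ in Lemma \ref{local}. So $d=1$ and $j=\deg\chi=3$. This means that all $a_i$ have at most simple poles, and that $\eta=\gamma/x+O(1)$ with $\gamma\ne0$. But
\[
a_2=6\eta^2+b_2+O(x^{-1}),\qquad a_1=4\eta^3+2b_2\eta+b_1+O(x^{-2}).
\]
These give $b_2\sim-6\gamma^2x^{-2}$ and $b_1\sim8\gamma^3x^{-3}$, although $b_1$ is an even function. So the $a_i$ and $\eta$ are regular at $0$.

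Elsewhere $\eta$ has at most simple poles, by Lemma \ref{local}(2). Add to $\eta$ a constant and multiples of functions $y/(y-y_0)$, so that $\eta(0)=0$ and each $y_0\ne0$ has a preimage at which $\eta$ is regular. This does not change $F$. Lemma \ref{local}(2), used at that preimage, shows that all solutions of $H^\flat u=\lambda u$ are meromorphic at $y_0$. Then $\Omega$ is meromorphic at every preimage, being a quotient of meromorphic solutions. So $\Omega e^{-z}$ is rational, and after a gauge transformation
\[
\Omega=e^z,\qquad\D(L)=\CC(z^2)[\theta_z+z].
\]

Replace $H$ by an affine function of itself, so that its leading term is $4\theta_z^2+(2a-4)\theta_z$ for some $a\in\CC$. The formal solutions of $H^\flat-\lambda$ at infinity are then $e^{z}z^{\nu_i}$ times power series in $1/z$ with constant term $1$, and their images under $z\mapsto-z$. Here $\nu_1,\nu_2$ are the roots of $4\nu^2+(2a-4)\nu=\lambda$. The point $z=0$ is a regular singularity, with exponents $\rho_1,\dots,\rho_4$ in $z$ which do not depend on $\lambda$. By Lemma \ref{local}(1), with $j=2d$, they include the classes $0,1$ modulo $2$. If $d=2$, they also include the classes $\frac12,\frac32$.

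The Wronskian with respect to $\theta_z$ is meromorphic at each $y_0\ne0$. It behaves like $z^{\sum\rho_i}$ at $0$, and like $z^{2\nu_1+2\nu_2+4}=z^{6-a}$ at infinity. (In the successive factorization, each of the four pairs of solutions with different exponentials contributes one extra factor $z$.) Hence
\begin{equation}\label{fuchs}
\rho_1+\rho_2+\rho_3+\rho_4\equiv6-a\pmod 2 .
\end{equation}

\step{Fifth step. Identification.}
Let $H_1$ be the operator of type II in the variable $z$, with this $a$ and with $b$ still to be chosen. It has the same leading term as $H$. By \eqref{II}, $H_1^\flat=e^zH_1e^{-z}$ lies in $\CC(y)[d/dy]$. Its exponents at $z=0$ are the roots of \eqref{gII}, namely $0$, $1$ and two numbers with sum $5-a$. One of these two can be prescribed by the choice of $b$.

If $d=1$, then \eqref{fuchs} lets us choose $b$ so that the exponents of $H^\flat$ and $H_1^\flat$ agree modulo $2$. If $d=2$, then $a$ is an odd integer by \eqref{fuchs}, and we take $b=a(a-2)/4$. The exponents of $H_1^\flat$ are then $0,1,2-\frac a2,3-\frac a2$, and again they agree with those of $H^\flat$ modulo $2$.

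Now apply Lemma \ref{rigid} on the $y$-line. We have $\delta_0\le12$, and $\delta_p=0$ for $p\ne0,\infty$. At infinity both formal connections are the direct sum of the same two connections of rank two, so $h_\infty\ge2$. Eight slopes of $\mathcal N_\lambda$ equal $\frac12$ and the others vanish. Thus
\[
\sum_p\delta_p\le12+(16+4-2)=30<32,
\]
and $H$ is equivalent to $H_1$ over $\D(L)$. For $d=1$ this is type II. For $d=2$ we have $\D(L)\subset\CC(x^2)[\theta]$. Writing $T_z=d/dz+1$ and $\beta=(a-2)/2$, we find $H_1=H_2^2-\beta^2$, where
\[
H_2=z(T_z^2-1)+\beta T_z=\theta+\tfrac14x^{-2}\theta(\theta+a-4)+\beta .
\]
As $a$ is odd, Lemma \ref{roots} shows that $H_2-\beta$ is equivalent over $\CC(x^2)[\theta]$ to a second-order operator of type III. This completes the proofs of Theorems \ref{red} and \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Lemmas \ref{seeds} and \ref{ring}, $vP$ belongs to the Fourier algebra of $H$ for some nonzero polynomial $v$. Lemma \ref{band} gives (1).

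The field $\CC(y)$ of Lemma \ref{ring} contains a power of $x$, by Theorem \ref{main} and Lemmas \ref{darboux} and \ref{seeds}. So we may take $y=x^r$. The algebra $\F\cap\CC[x]$ is contained in $\CC[y]$. It contains $v\CC[y]$ for some nonzero $v\in\CC[Q]$, because $\CC[y]$ is a finite $\CC[Q]$-module. This is (2).

The operators in (3) are the elements of $\F\cap\CC[\n]$. Let $B=\KK\cap\CC[\n]$. The proof of Lemma \ref{dich} shows that $B$ is $\CC[\n]$ or $\CC[(\n-c)^2]$. Choose $P$ as in Lemma \ref{norm}, and $\tilde P\in\D(L)$ with $P\tilde P=f(L)\neq0$ as in \eqref{fact}. Then the ideal $Bf(L)=P(P^{-1}BP)\tilde P$ consists of differential operators.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
For large $n$, the least $i$ with $\langle Qq_n,x^i\rangle=\langle q_n,Qx^i\rangle\ne0$ is $n-\deg Q$. This is also the least index in the expansion of $Qq_n$. So $Q$ is a balanced multiplier, and by Lemma \ref{darboux} we may use a balanced multiplier throughout the proof of Theorem \ref{red}. In case (B), and when $\n$ has order one, that proof gives the conclusion directly.

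In the remaining case, the element $Y$ in the fourth step of Section \ref{s4} has $k(Y)=k'(Y)$. By Lemma \ref{dix}, $\mu$ divides $2$. This excludes type IV, so $r=d$ and $k(Y)=k'(Y)=1$. By Lemma \ref{dix}(2) we may take $\phi$ of degree $2/\mu$. As $G$ has order $\mu$, the basic operator has order two.
\end{proof}

\subsection{Examples}\label{ex}
We check that types II and IV are needed. If $H$ is equivalent to $h(H')$ over $\CC(x)[\partial]$, the two operators have the same order, the same principal coefficient, and eigenvalues of the same degree in $n$. For generic $\lambda$, \eqref{fact} shows that their eigenvalue equations have the same monodromy, and that their Wronskians differ by a rational factor.

\medskip\noindent
1. Let $p_n^{a,b}$ be the polynomials of type II. The proof of Lemma \ref{seeds} shows that $\vartheta$ acts on them by a three-term relation and $x^2$ by a five-term relation. Exchanging the factors in $H=(x^2E_2+a\vartheta+b)E_2$ gives $E_2p_n^{a,b}=2n\,p_{n-1}^{a+4,\,b+2a+2}$ for large $n$. For $a=2$, $b=4$ the eigenvalues are $4n^2$, and
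\[
p_1=x+2,\qquad p_2=x^2+\tfrac73x+\tfrac53,\qquad p_3=x^3+\tfrac{21}5x^2+\tfrac{24}5x+2,
\]
with $\vartheta p_2=p_3+\frac2{15}p_2-\frac{10}9p_1$.

For generic $a,b$, the monodromy of $H-\lambda$ at $0$ has three distinct eigenvalues, by \eqref{gII}. If $H$ came from a basic operator $H'$ of another type, then $h$ would be quadratic and $H'$ would be of type III and order two. Such an $H'$ has at most one finite singularity, with two exponents independent of $\lambda$. The monodromy of $h(H')-\lambda$ would then have at most two distinct eigenvalues.

\medskip\noindent
2. Konhauser's operator $K=(\vartheta+a)E_r$, $r\ge2$, has linear eigenvalues, order $r+1$ and principal coefficient $x$. The only basic operators of another type compatible with these data are $\theta+c\,\partial^r(\theta+b)$. Their Wronskians are powers of $x$, whereas that of $K-\lambda$ is $x^{-a}e^{-(r+1)x}$. So Konhauser's polynomials are not Darboux transforms of a family of type I, II or III.

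\appendix
\section*{Appendix}

\subsection*{Proof of Lemma \ref{dix}}
We use two known results.
\begin{itemize}
\item If a derivation of a domain of characteristic zero restricts to a locally nilpotent derivation of a subring over which the domain is integral, then it is locally nilpotent \cite{Va}.
\item The kernel of a nonzero locally nilpotent derivation of $\CC[u,v]$ is $\CC[\zeta]$, where $\zeta$ is a component of a polynomial automorphism of the plane \cite{Re}.
\end{itemize}

We may take $g$ monic. Assign to $X^i\Theta^j$ and $G^i\Theta^j$ the symbols $u^{\mu i}(uv)^j$ and $v^{\mu i}(uv)^j$. This identifies $\A$, as a vector space, with the ring $\mathcal S$ spanned by the monomials $u^iv^j$ with $i\equiv j\pmod\mu$. Give $u$ and $v$ any positive weights, and let $\bar D$ be the part of highest weight in the symbol of $D$. The defining relations show that the associated graded algebra is $\mathcal S$. They also show that the commutator lowers weights by at least the weight of $uv$, and that it induces the Poisson bracket with $\{v,u\}=1/\mu$.

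Hence $\{\bar D,\cdot\}$ is locally nilpotent on $\mathcal S$, and so on $\CC[u,v]$. Thus $\bar D\in\CC[\zeta]$, and we may assume $\zeta(0,0)=0$. Every factor of $\bar D$ is weighted homogeneous. So $\bar D$ is proportional to a power of $\zeta$, and $\zeta$ is weighted homogeneous with a nonzero linear part. Therefore $\zeta$ has the form $\alpha u+\beta v^e$ or $\alpha u^e+\beta v$.

In particular, whenever $\bar D$ is a monomial it is a power of $u$ or of $v$. Taking one weight very small, we see that the symbol of $D$ has degree $\mu k$ in $u$, and that it contains $u^{\mu k}$ if $k>0$. The same holds for $v$ and $k'$. This proves (1).

If $0<k\le k'$, the part of the Newton polygon seen by positive weights is the single edge from $u^{\mu k}$ to $v^{\mu k'}$. For the corresponding weights, $\bar D$ is proportional to $(u+\beta v^e)^{\mu k}$, with $\beta\ne0$ and $k'=ek$. Since $u^{\mu k-1}v^e\in\mathcal S$, we have $e=\mu l-1$. The automorphism $e^{\ad cG^l}$ preserves this filtration and induces $u\mapsto u+clv^e$, $v\mapsto v$. For $c=-\beta/l$ it turns $\bar D$ into a multiple of $u^{\mu k}$. So it keeps $k$ and lowers $k'$. This proves (2), and (3) is symmetric. \qed

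\subsection*{Proof of Lemma \ref{rigid}}
We use the Euler-Poincar\'e formula for the middle extension of a connection on $\mathbb P^1$ (see \cite[Section 2.9]{Ka1} and \cite{BE}). It states that the de Rham cohomology of the middle extension of $\mathcal N_\lambda$ satisfies
\[
\dim H^0-\dim H^1+\dim H^2=2N^2-\sum_p\delta_p .
\]
Here $H^0$ is the space of rational horizontal sections of $\mathcal N_\lambda$, and $H^2$ is dual to the corresponding space for the dual connection. If the right-hand side is positive, there is a nonzero morphism between the two connections in one direction or the other.

Exchanging $L_0$ and $L_1$ if necessary, we obtain, for uncountably many $\lambda$, a nonzero operator $P_\lambda\in\CC(y)[d/dy]$ of order less than $N$ which maps the solutions of $L_0u=\lambda u$ to solutions of $L_1u=\lambda u$. By Cramer's rule, its coefficients have poles only at the singular points of $L_0$ and $L_1$. Hence infinitely many of the $P_\lambda$ lie in one finite-dimensional space $V$ of operators of order less than $N$.

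For $D\in V$, the remainder of $(L_1-\lambda)D$ on right division by $L_0-\lambda$ is linear in $D$ and polynomial in $\lambda$. This linear map has a kernel for infinitely many $\lambda$. So it annihilates, identically in $\lambda$, some nonzero $\sum_i\lambda^iD_i$ with $D_i\in V$. Put $P=\sum_iD_iL_0^i$. The nonzero summands have different orders, so $P\ne0$. The operator $L_1P-PL_0$ annihilates all local eigenfunctions of $L_0$, and is therefore zero. \qed

\end{document}
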